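\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
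\newcommand{\step}[1]{\par\smallskip\textbf{#1}\par\smallskip}

\begin{document}

\title{Fourier transforms split at infinity\\
and Ihara's constant over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A(q)$ be Ihara's constant, the largest limit of the ratio of the number of
rational points to the genus for curves over $\F_q$. We prove
$A(5)\geq 8/7$, $A(7)\geq 4/3$, $A(13)\geq 8/5$ and $A(19)\geq 14/5$.
It follows that $A(q)>1$ if and only if $q\geq5$; the cases $q=5$ and $q=7$
were open.

The previous records for these fields come from class field towers. Our curves
are cut out instead by the projective monodromy of $\ell$-adic Fourier
transforms. Their rational points lie over a wildly ramified point, where the
action of Frobenius is given by the principle of stationary phase.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
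\begin{abstract}
Nous prouvons que la constante d'Ihara v\'erifie $A(5)\geq 8/7$,
$A(7)\geq 4/3$, $A(13)\geq 8/5$ et $A(19)\geq 14/5$. Il en r\'esulte que
$A(q)>1$ si et seulement si $q\geq5$. Les courbes proviennent de la monodromie
projective de transform\'ees de Fourier $\ell$-adiques, et leurs points
rationnels du principe de la phase stationnaire.
\end{abstract}

\section*{Introduction}

Write $N_q(g)$ for the largest number of rational points on a curve of genus
$g$ over $\F_q$, and $A(q)=\limsup_{g\to\infty}N_q(g)/g$. Constructions based on
the Riemann--Roch theorem lose about $g$ of these points, which leads to the
following question.

\begin{problem}
\label{pb1}
Determine the finite fields $\F_q$ for which $A(q)>1$.
\end{problem}

(Curves whose points are counted are smooth, projective and geometrically
connected.)

Here are two places where this threshold appears:
\begin{itemize}
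\item Goppa's codes satisfy $k+d\geq n+1-g$, and the resulting asymptotic bound
$R+\delta\geq 1-1/A(q)$ of \cite{TVZ} is empty unless $A(q)>1$;
\item for multiplication in $\F_{q^k}$ by interpolation on a curve
(\cite{ChCh}), the Riemann--Roch count asks for $2k+g-1$ evaluation points.
\end{itemize}

The Drinfeld--Vl\u{a}du\c{t} bound $A(q)\leq\sqrt q-1$ of \cite{DV} excludes
$q\leq4$, and known constructions give $A(q)>1$ for all $q\geq8$
(see Section~\ref{sec:epilogue}). This leaves $q=5$ and $q=7$, where the best
published bounds are $A(5)\geq8/11$ (\cite{Temkine}, \cite{AM}) and
$A(7)\geq12/13$ (\cite{HS}).

\medskip

One way to bound $A(q)$ from below is to produce a Galois tower, that is, to
solve the next problem with as little ramification as possible.

\begin{problem}
\label{pb2}
Find an infinite Galois extension of $\F_q(t)$, ramified at finitely many
places, with finite inertia groups, and having a rational place whose
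decomposition group is equal to its inertia group.
\end{problem}

The places above such a place are rational at every finite level, and the
Riemann--Hurwitz formula gives the genus.

We give solutions of Problem~\ref{pb2} over prime fields which are economical
enough to settle Problem~\ref{pb1}: \emph{one has $A(q)>1$ exactly when
$q\geq5$} (Corollary~\ref{cor:main}). The numerical results are as follows.
\[
\begin{array}{c|l|l|c}
p & \text{previous lower bound} & \text{new lower bound} & \sqrt p-1\\ \hline
5 & 8/11=0.727\ldots\ \text{\cite{Temkine,AM}} & 8/7=1.142\ldots & 1.236\ldots\\
7 & 12/13=0.923\ldots\ \text{\cite{HS}} & 4/3=1.333\ldots & 1.645\ldots\\
13 & 4/3=1.333\ldots\ \text{\cite{LM}} & 8/5=1.6 & 2.605\ldots\\
19 & & 14/5=2.8 & 3.358\ldots
\end{array}
\]
(We know of no published bound specific to $p=19$.) The last two lines belong to
infinite families, given in Corollary~\ref{cor:families}.

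\medskip

The available constructions are of three kinds; the first two are surveyed in
\cite{Beelen}.
\begin{enumerate}[(i)]
\item Class field towers. Serre \cite{Serre} used the Golod--Shafarevich
inequality to prove $A(q)\geq c\log q$. Refinements of his method account for
the published records over prime fields, among them those in the table and those of
\cite{DM} for $p=2,3$.

\item Modular and recursive towers. These give $A(q)=\sqrt q-1$ when $q$ is a
square (\cite{Ihara}, \cite{TVZ}, \cite{GS}), and good bounds for every
non-prime $q$ (\cite{BBGS}). In Ihara's construction the supersingular points
split because their Frobenius is a scalar. The Frobenius of an abelian variety
over $\F_p$ is never a scalar, so this argument does not reach prime fields.
Good recursive towers over $\F_p$ do exist for $p\geq5$ (\cite{BR}), but they do
not compete with (i).

\item Fourier transforms, which are used here. We keep Ihara's idea of
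taking the projective monodromy of a local system. However, we look for the
split point at a place of wild ramification. As $z$ tends to infinity, an
exponential sum $\sum_w\psi(zf(w))$ behaves like a sum of terms
$\pm\psi(zf(w_0))$, one for each critical point $w_0$, times a common quadratic
Gauss sum. Suppose the critical points are rational and the signs agree. Then
the local Galois action becomes scalar over the Artin--Schreier curve
$y^p-y=z$, and the value of the Gauss sum plays no role.
\end{enumerate}

For $p=7,13,19$ we apply (iii) to explicit sums in one variable, whose sheaves
were studied by Katz \cite{Katz}. For $p=5$ we apply it to a local system of
rank two attached to a cusp form over $\F_5(x)$.

The method has a limited range. It gives nothing for $p=2,3$, and it can never
give more than $2(p+2)/(p-4)$, so that Serre's bound is better when $p$ is
large.

\section{Stationary phase}
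\label{sec:phase}

Let $p\geq5$ be a prime. Fix a prime $\ell\neq p$, an isomorphism
$\Ql\simeq\C$, and a nontrivial additive character $\psi$ of $\F_p$. Let
$\chi_2$ be the quadratic character of $\F_p^\times$, with $\chi_2(0)=0$.
Sheaves are constructible $\Ql$-sheaves defined over $\F_p$. We write
$\cL_\psi(\cdot)$ and $\cL_\chi(\cdot)$ for the Artin--Schreier and Kummer
sheaves.

Let $\Gamma$ be the absolute Galois group of $\F_p((T))$, and $I$ its inertia
subgroup. Given a sheaf $\cG$ on an open subset of the $x$-line and a point
$s\in\PP^1(\F_p)$, the local parameter $T=x-s$ (or $T=1/x$ if $s=\infty$) makes
the generic stalk of $\cG$ into a representation $\cG(s)$ of $\Gamma$. We put
\[
\Phi_s(\cG)=\cG(s)/\cG(s)^I .
\]
For $a\in\F_p^\times$, let $\kappa_a$ be the quadratic character of $\Gamma$
attached to $\sqrt{aT}$. It depends only on $\chi_2(a)$.

By a \emph{tame middle extension} we mean a sheaf $\cG=j_*\cG_0$ on $\Aff^1$,
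where $j:U\to\Aff^1$ is a dense open subset, and $\cG_0$ is lisse on $U$ and
tamely ramified at every point of $\PP^1\setminus U$. The Fourier transform of a
sheaf $\cG$ is the sheaf
\[
\widehat{\cG}=R^1\pr_{z!}\big(\cG(x)\otimes\cL_\psi(xz)\big)
\]
on the $z$-line. We always restrict it to $\Gm$.

The properties we need are found in \cite[1.3.2, 2.3, 2.4.3]{Laumon}; see also
\cite[7.3, 7.4]{Katz}.

\begin{theorem}[Laumon]
\label{th:Laumon}
Let $\cG=j_*\cG_0$ be a tame middle extension.
\begin{enumerate}[a)]
\item The sheaf $\widehat{\cG}$ is lisse on $\Gm$. It is geometrically
irreducible if $\cG_0$ is geometrically irreducible and nonconstant. Up to a
Tate twist, its dual is the pullback of $\widehat{j_*\cG_0^\vee}$ by
$z\mapsto-z$.
\item There is an exact sequence of representations of $I$
\[
0\to H^1_c(\Aff^1_{\overline{\F}_p},\cG)\to\widehat{\cG}(0)\to W\to
H^2_c(\Aff^1_{\overline{\F}_p},\cG)\to0,
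\]
where $I$ acts trivially on the cohomology groups. If $I$ acts on $\cG(\infty)$
by a direct sum of characters, then $W$ is a direct sum of as many tame
characters, of the same orders.
\item There is an exact functor $V\mapsto V^\natural$, independent of $\cG$,
from tame representations of $\Gamma$ to tame representations of $\Gamma$ of the
same dimension, with the following property. If $S=\Aff^1\setminus U$ consists of
rational points, then
\begin{equation}
\label{eq:phase}
\widehat{j_!\cG_0}(\infty)\simeq\bigoplus_{s\in S}
\cL_\psi(sz)\otimes\cG(s)^\natural
\end{equation}
as representations of $\Gamma$.
\end{enumerate}
\end{theorem}

The functor in c) is Laumon's $\mathcal{F}^{(0,\infty')}$. The point $x=\infty$
contributes nothing to \eqref{eq:phase}, because $\cG$ is tame there. It matters
for us that \eqref{eq:phase} holds for all of $\Gamma$, and not only for $I$.

The first lemma describes the origin.

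\begin{lemma}
\label{lem:zero}
Let $\cG$ be a tame middle extension. Suppose that $I$ acts on $\cG(\infty)$ by
a direct sum of nontrivial characters, of orders dividing an integer $e$ prime
to $p$. Then $I$ acts on $\widehat{\cG}(0)$ through a cyclic group of order
dividing $e$.
\end{lemma}
\begin{proof}
Inertia at infinity has no coinvariants, so $H^2_c=0$, and $\widehat{\cG}(0)$ is
an extension of $W$ by a trivial representation. Wild inertia acts unipotently
and through a finite group, hence trivially. A topological generator $\tau$ of
tame inertia satisfies $1+\tau+\dots+\tau^{e-1}=0$ on $W$. Therefore
$\tau^e=1$ on $\widehat{\cG}(0)$.
\end{proof}

The second lemma describes the point at infinity. It is the source of all our
rational points.

\begin{lemma}
\label{lem:infinity}
Let $\cG$ be a tame middle extension, and $S$ the set of points of $\Aff^1$
where it is not lisse. Suppose that $S\subset\F_p$, that $|S|\geq2$, and that
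there is a character $\theta$ of $\Gamma$ with
\begin{equation}
\label{eq:equal}
\Phi_s(\cG)\simeq\theta\qquad\text{for all }s\in S.
\end{equation}
Then
\begin{equation}
\label{eq:scalar}
\widehat{\cG}(\infty)\simeq\theta^\natural\otimes
\bigoplus_{s\in S}\cL_\psi(sz).
\end{equation}
In particular, the elements of $\Gamma$ acting on $\widehat{\cG}(\infty)$ as
scalars are exactly those which fix a root $y$ of $y^p-y=z$.
\end{lemma}
\begin{proof}
The Fourier transform of
$0\to j_!\cG_0\to\cG\to\bigoplus_s s_*\cG(s)^I\to0$ is an exact sequence
\begin{equation}
\label{eq:ses}
0\to\bigoplus_{s\in S}\cL_\psi(sz)\otimes\cG(s)^I\to
\widehat{j_!\cG_0}\to\widehat{\cG}\to0 .
\end{equation}
The same sequence exists for a geometrically constant sheaf $V$, with $U=\Gm$.
In that case $\widehat V=0$ on $\Gm$, and \eqref{eq:phase} shows that
$V^\natural\simeq V$ for every unramified representation $V$.

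The characters $\cL_\psi(sz)$ of $\Gamma$ have pairwise distinct restrictions to
wild inertia. So at infinity \eqref{eq:ses} is the direct sum of its isotypic
parts for wild inertia, and each part is stable under $\Gamma$. By
\eqref{eq:phase} we obtain
\[
\widehat{\cG}(\infty)\simeq\bigoplus_{s\in S}\cL_\psi(sz)\otimes\theta_s,
\]
where $\theta_s$ is the quotient of $\cG(s)^\natural$ by a subrepresentation
isomorphic to $\cG(s)^I$. Thus $\theta_s$ has dimension one. By exactness of the
functor,
\[
\theta_s\simeq\det\cG(s)^\natural\otimes\big(\det\cG(s)^I\big)^{-1}
\simeq\Phi_s(\cG)^\natural\simeq\theta^\natural .
\]
This is \eqref{eq:scalar}. For $s\neq s'$ in $\F_p$, the kernel of
$\cL_\psi((s-s')z)$ is the stabilizer of $y$, which gives the last assertion.
\end{proof}

\section{Construction of split towers}
\label{sec:towers}

Let $\cH$ be a lisse sheaf of rank $r$ on $\Gm$, with coordinate $t$. Its
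\emph{projective monodromy} is the associated homomorphism
\[
\rho:\Gal\big(\F_p(t)^{\mathrm{sep}}/\F_p(t)\big)\longrightarrow\PGL_r(\Ql).
\]
The image of $\rho$ is a compact $\ell$-adic Lie group, in particular a
profinite group. Twisting $\cH$ by a sheaf of rank one does not change $\rho$.

Let $n$ divide $p-1$, and put
\[
t=z^n,\qquad z=y^p-y .
\]
The extension $\F_p(y)/\F_p(t)$ is Galois, with group
$B_n=\{y\mapsto ay+b\;:\;a,b\in\F_p,\ a^n=1\}$. It is totally ramified at infinity.
Its only other ramification is at the $p$ places above $t=0$, with index $n$.
Since both fields have genus $0$, the different exponent at infinity is
\begin{equation}
\label{eq:different}
2np-2-p(n-1)=np+p-2 .
\end{equation}

\begin{definition}
\label{def:split}
Let $n$ divide $p-1$ and let $e$ be prime to $p$. We say that $\cH$ is
\emph{split of type $(n,e)$} if:
\begin{enumerate}[a)]
\item the image under $\rho$ of the inertia group at $0$ has order dividing $e$;
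\item the restriction of $\rho$ to the decomposition group at $\infty$ cuts out
the extension $\F_p((1/y))$ of $\F_p((1/t))$.
\end{enumerate}
\end{definition}

Write $[n]$ for the map $z\mapsto z^n$.

\begin{lemma}
\label{lem:descent}
Suppose that $[n]^*\cH$ is the twist by a sheaf of rank one of $\widehat{\cG}$,
where $\cG$ satisfies the hypotheses of Lemma~\ref{lem:infinity}. Then $\cH$
satisfies condition b).
\end{lemma}
\begin{proof}
Let $M/\F_p((1/t))$ be the Galois extension cut out by $\rho$.
Lemma~\ref{lem:infinity} says that $M(z)=\F_p((1/y))$. So $M$ is the fixed field
of a normal subgroup of $B_n$ which meets the group of translations trivially.
Such a subgroup commutes with the translations. As these are their own
centralizer in $B_n$, the subgroup is trivial.
\end{proof}

\begin{proposition}
\label{prop:tower}
Suppose that $\cH$ is split of type $(n,e)$ and that the image $G$ of $\rho$ is
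infinite. Then $(p-2)e>np$, and
\begin{equation}
\label{eq:bound}
A(p)\geq\frac{2e}{(p-2)e-np}.
\end{equation}
\end{proposition}
\begin{proof}
Let $G_0$ be the image of the inertia group at $0$, of order $e'$ dividing $e$.
Let $G_\infty$ be the image of the decomposition group at $\infty$, of order
$np$. Take an open normal subgroup of $G$ meeting $G_0$ and $G_\infty$
trivially. Its index $m$ can be chosen arbitrarily large. Let $E/\F_p(t)$ be the
corresponding Galois extension, of degree $m$.

Above $\infty$, the field $E$ has $m/(np)$ places. Each has completion
$\F_p((1/y))$, and is therefore rational. In particular $\F_p$ is the constant
field of $E$, and $E$ is the function field of a curve $X$ with
\[
|X(\F_p)|\geq\frac{m}{np}.
\]
The extension is tame at $0$ and unramified outside $\{0,\infty\}$. By
\eqref{eq:different}, the Riemann--Hurwitz formula reads
\[
2g(X)-2=m\left(-2+\Big(1-\frac1{e'}\Big)+\frac{np+p-2}{np}\right)
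=\frac{m}{np}\left(p-2-\frac{np}{e'}\right).
\]
When $m$ tends to infinity, so does $|X(\F_p)|$, and hence so does $g(X)$. The
last factor is therefore positive, and
\[
\frac{|X(\F_p)|}{g(X)-1}\geq\frac{2}{p-2-np/e'}\geq\frac{2}{p-2-np/e}.
\qedhere
\]
\end{proof}

To show that $G$ is infinite, it is often enough to look at one trace. The next
lemma is the easy half of Katz's integrality criterion for finite monodromy
\cite[8.14]{Katz}.

\begin{lemma}
\label{lem:infinite}
Let $c:\F_p\to\Z$ and $P:\F_p\to\F_p$ be functions, and put
$\Sigma=\sum_xc(x)\psi(P(x))$. Suppose that, at some point of $\F_p^\times$, the
Frobenius of $\cH$ has trace $-\Sigma$ and eigenvalues of absolute value
$\sqrt p$. If
\begin{equation}
\label{eq:moment}
\sum_{x\in\F_p}c(x)P(x)^k\neq0\quad\text{in }\F_p
\end{equation}
for some $k$ with $0\leq k<(p-1)/2$, then $\rho$ has infinite image.
\end{lemma}
\begin{proof}
Let $\lambda=\psi(1)-1$, and let $v$ be the valuation of $\Z[\psi(1)]$ with
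$v(\lambda)=1$. It satisfies $v(p)=p-1$ and is invariant under complex
conjugation. Lifting the values of $P$ to $\{0,\dots,p-1\}$, we have
\[
\Sigma=\sum_{k\geq0}c_k\lambda^k,\qquad
c_k=\sum_xc(x)\binom{P(x)}{k}\in\Z .
\]
The least $k$ satisfying \eqref{eq:moment} is also the least $k$ with
$p\nmid c_k$. Hence $v(\Sigma)<(p-1)/2$, and $\Sigma\overline\Sigma/p$ is not an
algebraic integer.

If the Frobenius had finite order in $\PGL_r$, we could write $\Sigma=\alpha u$,
where $|\alpha|^2=p$ and $u$ is a sum of roots of unity. Then
$\Sigma\overline\Sigma/p=u\overline u$ would be an algebraic integer.
\end{proof}

\section{Application to exponential sums in one variable}
\label{sec:sums}

We begin with the simplest case.

\begin{proposition}
\label{prop:seven}
We have $A(7)\geq4/3$.
\end{proposition}
\begin{proof}
Over $\F_7$, let $\cG$ be the middle extension of $\cL_{\chi_2}(x^3-1)$. Then
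$S=\{1,2,4\}$, and $\Phi_s(\cG)=\kappa_{3s^2}=\kappa_3$ for every $s\in S$.
Inertia at infinity acts by the character of order $2$. By
Lemmas~\ref{lem:zero} and~\ref{lem:infinity}, $\widehat{\cG}$ is split of type
$(1,2)$.

Its Frobenius at $z=1$ has trace $-\sum_x\chi_2(x^3-1)\psi(x)$, and eigenvalues
of absolute value $\sqrt7$ by Weil's theorem. Moreover
\[
\sum_{x\in\F_7}\chi_2(x^3-1)=\chi_2(-1)+3\chi_2(-2)=-4 ,
\]
so Lemma~\ref{lem:infinite} applies with $k=0$. Now \eqref{eq:bound} gives
$A(7)\geq4/(10-7)$.
\end{proof}

For larger $p$, the bound \eqref{eq:bound} is only useful when $e$ is close to
$n$. We shall reach $e=n+1$.

Let $n$ divide $p-1$, with $2\leq n<p-1$, and put $d=n+1$. Let $\chi$ be either
the constant function $1$ or $\chi_2$. Accordingly, let $\cL_\chi$ be either the
constant sheaf on $\Aff^1$ or the quadratic Kummer sheaf extended by zero.
Consider on $\Gm$ the sheaf
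\[
\cH_{n,\chi}=R^1\pr_{t!}\big(\cL_\chi(x)\otimes\cL_\psi(d\cdot x-x^d/t)\big).
\]
At $t\in\F_p^\times$ its Frobenius has trace
$-\sum_x\chi(x)\psi(d\cdot x-x^d/t)$, and eigenvalues of absolute value
$\sqrt p$, again by Weil's theorem. Up to normalization, these are Kloosterman
and hypergeometric sheaves of \cite{Katz}. The case $d=7$, $\chi=\chi_2$, which
will serve for $p=19$, is Katz's example with monodromy group $G_2$.

\begin{proposition}
\label{prop:binomial}
The sheaf $\cH_{n,\chi}$ is lisse on $\Gm$. It is split of type $(n,n+1)$ in each
of the following cases:
\begin{enumerate}[a)]
\item $\chi=1$ and $(p-1)/n$ is even;
\item $\chi=\chi_2$ and $-2n$ is a square in $\F_p$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use one change of variables for each end of $\Gm$.

\step{Step 1. The origin.}

Put $t=u^d$ and $x=uv$. Then
\[
[d]^*\cH_{n,\chi}\simeq\cL_\chi(u)\otimes
R^1\pr_{u!}\big(\cL_\chi(v)\otimes\cL_\psi(d\cdot uv-v^d)\big).
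\]
Up to scaling $u$, the second factor is the Fourier transform of
$\cL_\chi(v)\otimes\cL_\psi(-v^d)$, whose slope at infinity is $d>1$. It is
therefore lisse on the whole $u$-line (\cite[7.3.9]{Katz}). So $\cH_{n,\chi}$ is
lisse on $\Gm$, and its projective monodromy becomes unramified at $0$ on
adjoining $t^{1/d}$. This is condition a) of Definition~\ref{def:split}.

\step{Step 2. The point at infinity.}

Put $t=z^n$ and $x=zw$. The phase becomes $zf(w)$, with $f(w)=d\cdot w-w^d$, so
that
\[
[n]^*\cH_{n,\chi}\simeq\cL_\chi(z)\otimes\widehat{\cG},
\qquad\cG=f_*\cL_\chi .
\]
Since $d<p$, the sheaf $\cG$ is a tame middle extension. By
Lemma~\ref{lem:descent} it remains to check the hypotheses of
Lemma~\ref{lem:infinity}.

We have $f'(w)=d(1-w^n)$. The critical points are thus the $n$-th roots of unity
$w_0$, which lie in $\F_p$. Near such a point,
\[
f(w)=nw_0-\frac{dn}{2w_0}(w-w_0)^2+\cdots .
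\]
The critical values $s=nw_0$ are distinct and nonzero. With $T=f(w)-s$, the
completion of $\F_p(w)$ at $w_0$ is $\F_p((T))\big(\sqrt{-2dnw_0T}\big)$. The
sheaf $\cL_\chi$ is unramified at $w_0$, with Frobenius $\chi(w_0)$. Let $\eta$
be the unramified character of $\Gamma$ taking this value on Frobenius. Then
$w_0$ contributes $\eta\oplus\eta\kappa_{-2dnw_0}$ to $\cG(s)$, and the other
points of the fibre contribute unramified representations. Hence
\[
\Phi_{nw_0}(\cG)=
\begin{cases}
\kappa_{-2dnw_0}&\text{if }\chi=1,\\
\kappa_{-2dn}&\text{if }\chi=\chi_2 .
\end{cases}
\]

In case a) there is no other point in $S$. Every $w_0$ is a square, so
\eqref{eq:equal} holds.

In case b) the set $S$ also contains $0$. The map $f$ is \'etale above $0$, and
$f(w)=d\cdot w+\cdots$ near $w=0$, so $\Phi_0(\cG)=\kappa_d$. This equals
$\kappa_{-2dn}$ because $-2n$ is a square.
\end{proof}

\begin{corollary}
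\label{cor:families}
\leavevmode
\begin{enumerate}[a)]
\item If $p\equiv1\pmod4$ and $p\geq13$, then
\[
A(p)\geq\frac{p+3}{p-3}.
\]
\item If $p\equiv1$ or $19\pmod{24}$, then
\[
A(p)\geq\frac{2(p+2)}{p-4}.
\]
\end{enumerate}
In particular $A(13)\geq8/5$ and $A(19)\geq14/5$.
\end{corollary}
\begin{proof}
In case a), take $n=(p-1)/4\geq3$, $\chi=1$ and $k=n$. In case b), take
$n=(p-1)/3$, $\chi=\chi_2$ and $k=n/2$. In the latter case $-2n=2/3$ in $\F_p$,
which is a square because $6$ is. So in both cases $\cH_{n,\chi}$ is split of
type $(n,d)$.

We check \eqref{eq:moment} for some $t$. In $\F_p$ we have
\begin{equation}
\label{eq:expand}
\sum_x\chi(x)\Big(d\cdot x-\frac{x^d}t\Big)^k
=\sum_{a=0}^k\binom ka d^{k-a}\Big(\frac{-1}t\Big)^a\sum_x\chi(x)x^{k+an}.
\end{equation}
In case a), the inner sum for $a=3$ is $\sum_xx^{4n}=-1$. In case b) we have
$\chi(x)=x^{3n/2}$, and the inner sum for $a=1$ is $\sum_xx^{3n}=-1$. So
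\eqref{eq:expand} is a nonzero polynomial in $1/t$, of degree at most
$k<(p-1)/2$. It cannot vanish on all of $\F_p^\times$, and
Lemma~\ref{lem:infinite} shows that the projective monodromy is infinite.

For $e=d=n+1$, the bound \eqref{eq:bound} is $2d/(p-2d)$. It remains to
substitute $d=(p+3)/4$ and $d=(p+2)/3$.
\end{proof}

\section{Application to automorphic forms: the field with five elements}
\label{sec:five}

Over $\F_5$ we look for a sheaf which is split of type $(1,4)$. It will be the
Fourier transform of a sheaf of rank two with unipotent monodromy at $0$, $1$ and
$-1$. Condition \eqref{eq:equal} then asks that three Atkin--Lehner signs be
equal. We obtain this from a Poincar\'e series, which is the standard way to
prescribe local components. The point is to do so without allowing
ramification at any auxiliary place.

Let $F=\F_5(x)$, with ring of ad\`eles $\Ad$, completions $F_v$ and valuation
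rings $O_v$. Let $S=\{0,1,-1\}$, and let $\chi$ be a character of $\F_5^\times$
of order $4$. Note that $\chi(-1)=-1$. We use the local and global theory of
$\mathrm{GL}_2$ as set out in \cite{JL} and \cite{BH}.

\begin{lemma}
\label{lem:cusp}
There is a cuspidal automorphic representation $\pi$ of $\PGL_2(\Ad)$ such that:
\begin{enumerate}[a)]
\item $\pi_v$ is unramified for $v\notin S\cup\{\infty\}$;
\item for $s\in S$, $\pi_s$ is the twist $\St\otimes\eta$ of the Steinberg
representation by an unramified character with $\eta^2=1$, the same at the three
places;
\item $\pi_\infty$ is the principal series attached to $(\mu,\mu^{-1})$, where
$\mu$ is tame and induces $\chi$ on $\F_5^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are four steps.

\step{Step 1. A compact open subgroup.}

Choose three distinct lines $l_0,l_1,l_{-1}$ in $\F_5^2$, and put
\[
l_\infty=l_0 .
\]
For $v\in S\cup\{\infty\}$, let $J_v\subset\PGL_2(O_v)$ be the Iwahori subgroup
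of elements whose reduction stabilizes $l_v$. For $s\in S$, let $J_s^+$ be the
normalizer of $J_s$ in $\PGL_2(F_s)$. It contains $J_s$ with index $2$. The other
coset consists of the classes of matrices in $M_2(O_s)$ whose determinant has
valuation $1$, and whose reduction has $l_s$ as both kernel and image. Put
\[
K=J_\infty\times\prod_{s\in S}J_s^+\times
\prod_{v\notin S\cup\{\infty\}}\PGL_2(O_v).
\]
We claim that
\begin{equation}
\label{eq:trivial}
\PGL_2(F)\cap K=\{1\}.
\end{equation}

Let $\gamma$ lie in this intersection. Represent it by a matrix $M$ over
$\F_5[x]$ with coprime entries, and let $\delta$ be the largest degree of an
entry. The conditions at the finite places say that $\det M$ is a nonzero
constant times $\prod_{s\in S'}(x-s)$, where $S'=\{s\in S:\gamma\notin J_s\}$.
The condition at infinity says that $x^{-\delta}M\in\mathrm{GL}_2(O_\infty)$. Hence
$|S'|=2\delta$, and $\delta\leq1$.

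If $\delta=0$, then $M$ is constant and stabilizes three distinct lines, so
$\gamma=1$.

Suppose $\delta=1$, and write $S'=\{a,b\}$. The matrix $M$ is determined by
$M(a)$ and $M(b)$. In a basis whose two vectors span $l_a$ and $l_b$, it is
\[
M=\begin{pmatrix}0&\beta(x-b)\\ \beta'(x-a)&0\end{pmatrix},
\qquad\beta,\beta'\in\F_5^\times .
\]
Put $h=\beta'(x-a)/(\beta(x-b))$. At a rational place $v\neq a,b$, a line
stable under the reduction of $\gamma$ is not a coordinate axis, and the square
of its slope is $h(v)$. Apply this to the line $l_\infty=l_0$ at $v=\infty$. We
find first that $0\notin S'$. Applying it also at $v=0$, we find that
$h(0)=h(\infty)$. This is impossible, since $h$ has degree one. So
\eqref{eq:trivial} holds.

\step{Step 2. A cusp form.}

Define a character $\omega$ of $K$ by $\omega(k)=\chi(\alpha/\alpha')$, where
$\alpha$ and $\alpha'$ are the eigenvalues of the reduction of $k_\infty$ on
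$l_\infty$ and on $\F_5^2/l_\infty$. By \eqref{eq:trivial} there is a well
defined nonzero function $\varphi$ on $\PGL_2(F)\backslash\PGL_2(\Ad)$,
supported on $\PGL_2(F)K$, such that
\[
\varphi(\gamma k)=\omega(k)\qquad(\gamma\in\PGL_2(F),\ k\in K).
\]

Let $N$ be the upper unipotent subgroup, and
$\varphi_N(g)=\int_{N(F)\backslash N(\Ad)}\varphi(ug)\,du$ the constant term. It
is left invariant under $N(\Ad)$ and under the diagonal matrices of
$\PGL_2(F)$. On the right it transforms under $K$ by $\omega$.

By the Iwasawa decomposition, every $g$ lies in $N(\Ad)ak$, with $a$ diagonal and
$k\in\prod_v\PGL_2(O_v)$. The two orbits of the upper triangular group on lines
in $\F_5^2$ each contain a coordinate axis. So we may assume that the reduction
of $k_v$ takes $l_v$ to a coordinate axis, for each $v\in S\cup\{\infty\}$. Let
$\gamma=\diag(2,1)\in\PGL_2(F)$. Then $k^{-1}\gamma k\in K$, and
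\[
\varphi_N(ak)=\varphi_N(\gamma ak)=\varphi_N(ak\cdot k^{-1}\gamma k)
=\chi(2)^{\pm1}\varphi_N(ak).
\]
As $\chi(2)\neq1$, the constant term vanishes. Thus $\varphi$ is a cusp form,
and some irreducible cuspidal representation $\pi$ contains a nonzero vector on
which $K$ acts by $\omega$.

\step{Step 3. The local components.}

Assertion a) is clear. The representation $\pi_\infty$ contains the character
$\omega$ of an Iwahori subgroup. It is therefore a subquotient of a principal
series attached to $(\mu,\mu^{-1})$, with $\mu$ as in c) (\cite[\S14]{BH}).
This principal series is irreducible, because $\mu^2$ is ramified. This gives c).

For $s\in S$, the representation $\pi_s$ is infinite dimensional and has a vector
fixed by $J_s$. So it is either unramified, or of the form $\St\otimes\eta$ with
$\eta$ unramified and $\eta^2=1$. In the second case the $J_s$-fixed vectors form
a line. The group $J_s^+/J_s$ acts on this line by a sign, and the two choices of
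$\eta$ give opposite signs. Our vector is fixed by $J_s^+$, so $\eta$ is the same
at all the places of $S$ where $\pi$ is ramified.

\step{Step 4. All three places are ramified.}

Let $m\leq3$ be the number of these places. The conductor of $\pi$ has degree
$m+2$. Its $L$-function is a polynomial in $5^{-\sigma}$ with constant term $1$,
and it satisfies
\[
L(\pi,\sigma)=\varepsilon\cdot5^{(m-2)(1/2-\sigma)}L(\pi,1-\sigma),
\qquad\varepsilon=\prod_v\varepsilon(\pi_v,1/2).
\]
So this polynomial has degree $m-2$, and $m\geq2$.

Suppose $m=2$. Then $L(\pi,\sigma)=1$, and hence $\varepsilon=1$. On the other
hand, the local root numbers are signs, independent of the additive character.
They equal $1$ at the unramified places, take the same value at the two
Steinberg places, and equal $\mu(-1)=\chi(-1)=-1$ at infinity. This gives
$\varepsilon=-1$, a contradiction. So $m=3$, which proves b).
\end{proof}

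\begin{proposition}
\label{prop:five}
We have $A(5)\geq8/7$.
\end{proposition}
\begin{proof}
We use the Langlands correspondence over function fields, due to Drinfeld in
rank two, in the form of \cite[Th.~VI.9, Cor.~VII.5]{Lafforgue}. It attaches to
$\pi$ an irreducible lisse sheaf $\cG_0$ of rank two on $\Aff^1\setminus S$, with
trivial determinant, whose local representation at every place corresponds to
$\pi_v$ under the local Langlands correspondence. Let $\cG=j_*\cG_0$.

\step{Step 1. The sheaf $\widehat{\cG}$ is split of type $(1,4)$.}

For $s\in S$, inertia acts on $\cG(s)$ unipotently and nontrivially. The quotient
$\Phi_s(\cG)$ is an unramified character determined by $\eta$, and so is
independent of $s$. On $\cG(\infty)$, inertia acts by two characters of order
$4$. Thus $\cG$ is a tame middle extension. By Lemmas~\ref{lem:zero}
and~\ref{lem:infinity}, $\widehat{\cG}$ has rank $3$ and is split of type
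$(1,4)$.

For $(n,e)=(1,4)$, the bound \eqref{eq:bound} is $8/(12-5)$. So it remains to
show that the projective monodromy group $G\subset\PGL_3(\C)$ of
$\widehat{\cG}$ is infinite. Suppose it is finite, and let $E/\F_5(z)$ be the
corresponding Galois extension.

\step{Step 2. The group $G$ is the alternating group $\mathfrak{A}_6$.}

The sheaf $\cG_0$ is irreducible, hence geometrically semisimple. Its geometric
monodromy contains a nontrivial unipotent element, so it is geometrically
irreducible. By Theorem~\ref{th:Laumon}.a, the group $G$ is irreducible.

The decomposition group at infinity in $G$ has order $5$. By
Theorem~\ref{th:Laumon}.b, a generator of inertia at $0$ has one eigenvalue $1$
and two eigenvalues of order $4$. Its image in $G$ therefore has order exactly
$4$.

If $G$ were imprimitive, it would permute three lines transitively, and $E$ would
contain a cubic extension of $\F_5(z)$. A group of order $5$ acts trivially on
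three objects, so $\infty$ would split completely in this extension. It would
then be a geometrically connected cover of $\PP^1$ of degree $3$, tame and
unramified outside $0$. The Riemann--Hurwitz formula forbids this.

So $G$ is primitive. The finite primitive subgroups of $\PGL_3(\C)$ are three
groups of orders $36$, $72$ and $216$, and the simple groups $\mathfrak{A}_5$,
$\mathrm{PSL}_2(\F_7)$ and $\mathfrak{A}_6$ (\cite[Ch.~V]{Blichfeldt}). Only
$\mathfrak{A}_6$ has both an element of order $5$ and an element of order $4$.

\step{Step 3. The group $\mathfrak{A}_6$ is impossible.}

The sheaf $\cG_0$ is self-dual. By Theorem~\ref{th:Laumon}.a, the pullback of
$\widehat{\cG}$ by $z\mapsto-z$ is a twist of its dual. A representation and its
dual have the same projective kernel. Hence $E$ is Galois over $\F_5(z^2)$, with
a group $G^+$ of order $720=16\cdot45$ in which $G$ has index $2$.

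In $G^+$, the inertia group at $z^2=0$ has order $8$. It is tame, and so is
generated by one element $\tau$. The residue field of this place is $\F_5$, so a
Frobenius element $\phi$ of the decomposition group satisfies
\[
\phi\tau\phi^{-1}=\tau^5 .
\]
The same relation holds for every odd power of $\phi$. We may thus assume that
the order of $\phi$ is a power of $2$.

The group $Q=\langle\tau,\phi\rangle$ is then a nonabelian $2$-group containing
$\langle\tau\rangle$. It has order at least $16$, so it is a Sylow subgroup of
$G^+$. Therefore $Q\cap G$ is a Sylow $2$-subgroup of $\mathfrak{A}_6$, that is,
a dihedral group of order $8$, whose centre has order $2$. But $\tau^2$ lies in
$Q\cap G$, has order $4$, and commutes with both $\tau$ and $\phi$. This
contradiction shows that $G$ is infinite.
\end{proof}

\section{Epilogue}
\label{sec:epilogue}

To finish with Problem~\ref{pb1}, we need a bound valid for all remaining primes.
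Serre's method gives one. The next lemma is routine, and for $p=13$ its
conclusion is in \cite{LM}; we include a proof for completeness.

\begin{lemma}
\label{lem:Serre}
For every prime $p\geq13$ we have $A(p)\geq4/3$.
\end{lemma}
\begin{proof}
We use the following form of the Golod--Shafarevich criterion
(\cite[\S2.7]{NX}). Let $X$ be a curve of genus $g\geq2$ over $\F_p$, and $Z$ a
nonempty set of rational points. Suppose that $X$ has an unramified cover with
group $(\Z/2\Z)^r$ in which $Z$ splits completely, where
$r\geq2+2\sqrt{|Z|+1}$. Then $A(p)\geq|Z|/(g-1)$.

Take $P=\prod_{i=1}^{10}(x-a_i)$, with distinct $a_i\in\F_p$. Among the $p-10\geq3$
other elements of $\F_p$, choose $b_1\neq b_2$ such that $P(b_1)P(b_2)$ is a
square. The curve $X:y^2=P(b_1)P(x)$ has genus $4$, and has a set $Z$ of four
rational points above $b_1$ and $b_2$.

The functions $c\prod_{i\in J}(x-a_i)$, with $c\in\F_p^\times$ and $|J|$ even,
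form a group of order $2^{10}$ modulo squares. At least $2^8$ of these classes
take square values at $b_1$ and $b_2$. Their square roots generate an unramified
extension of $\F_p(X)$, of degree at least $2^7$, in which $Z$ splits. Since
$7\geq2+2\sqrt5$, the criterion applies.
\end{proof}

\begin{corollary}
\label{cor:main}
For a prime power $q$, we have $A(q)>1$ if and only if $q\geq5$. In that case
$A(q)\geq8/7$.
\end{corollary}
\begin{proof}
If $q\leq4$, then $A(q)\leq\sqrt q-1\leq1$ by \cite{DV}. The cases $q=5$ and
$q=7$ are Propositions~\ref{prop:five} and~\ref{prop:seven}. We have
$A(11)\geq8/7$ by \cite{HS}, and Lemma~\ref{lem:Serre} covers the other primes.
If $q\geq9$ is a square, then $A(q)=\sqrt q-1\geq2$ by \cite{Ihara}. Finally, if
$q=p^{2m+1}$ for any prime $p$ and any $m\geq1$, then \cite{BBGS} gives
\[
A(q)\geq2\left(\frac1{p^m-1}+\frac1{p^{m+1}-1}\right)^{-1}\geq\frac32 .
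\qedhere
\]
\end{proof}

In particular, Goppa's construction gives arbitrarily long codes with
$R+\delta\geq1/8$ over $\F_5$, and with $R+\delta\geq1/4$ over $\F_7$.

\begin{remark}
In the proof of Proposition~\ref{prop:tower}, the part of the tower above $X$ is
unramified, and the points of $X$ above $\infty$ split completely in it. Its
Galois group is an infinite $\ell$-adic Lie group. Such towers are
counterexamples to the function field analogue of the unramified Fontaine--Mazur
conjecture (see \cite{AH}). The earlier examples known to us, those of Ihara
\cite{Ihara83} and of Frey--Kani--V\"olklein \cite{FKV}, come from supersingular
points and are defined over fields of square order.
\end{remark}

\begin{remark}
The four values in the table are the best that Proposition~\ref{prop:tower} can
give. Put $m=e(p-1)/n$, an integer prime to $p$. The right side of
\eqref{eq:bound} is
\[
\frac{2m}{(p-2)m-p(p-1)} .
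\]
It is positive only for $m\geq p+2$, and it then decreases with $m$. The value
$m=p+2$ is that of Corollary~\ref{cor:families}.b. For $p=5,7,13$ we reached
$m=16,12,16$. The next smaller admissible values, $m=14,11,15$, would give
$14/11$, $22/13$ and $10/3$, and each of these exceeds $\sqrt p-1$.

Further progress along these lines would thus need other ramification data, for
instance a larger wild inertia group. We do not know whether this can improve the
bounds for $p=2$ or $p=3$, or give bounds that grow with $p$. The exact value of
$A(p)$ remains unknown for every prime $p$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AH} J.~D. Achter, J. Holden, Notes on an analogue of the
Fontaine--Mazur conjecture, \emph{J. Th\'eor. Nombres Bordeaux} 15 (2003),
627--637.

\bibitem{AM} B. Angl\`es, C. Maire, A note on tamely ramified towers of global
function fields, \emph{Finite Fields Appl.} 8 (2002), 207--215.

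\bibitem{BBGS} A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, Towers of
function fields over non-prime finite fields, \emph{Moscow Math. J.} 15 (2015),
1--29.

\bibitem{BR} A. Bassa, C. Ritzenthaler, Good recursive towers over prime fields
exist, arXiv:1807.05714.

\bibitem{Beelen} P. Beelen, A survey on recursive towers and Ihara's constant,
arXiv:2203.03310.

\bibitem{Blichfeldt} H.~F. Blichfeldt, \emph{Finite collineation groups},
University of Chicago Press, 1917.

\bibitem{BH} C.~J. Bushnell, G. Henniart, \emph{The local Langlands conjecture
for $\mathrm{GL}(2)$}, Grundlehren Math. Wiss. 335, Springer, 2006.

\bibitem{ChCh} D.~V. Chudnovsky, G.~V. Chudnovsky, Algebraic complexities and
algebraic curves over finite fields, \emph{J. Complexity} 4 (1988), 285--316.

\bibitem{DV} V.~G. Drinfeld, S.~G. Vl\u{a}du\c{t}, Number of points of an
algebraic curve, \emph{Funct. Anal. Appl.} 17 (1983), 53--54.

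\bibitem{DM} I. Duursma, K.-H. Mak, On lower bounds for the Ihara constants
$A(2)$ and $A(3)$, arXiv:1102.4127.

\bibitem{FKV} G. Frey, E. Kani, H. V\"olklein, Curves with infinite
$K$-rational geometric fundamental group, in \emph{Aspects of Galois theory},
London Math. Soc. Lecture Note Ser. 256, 1999, 85--118.

\bibitem{GS} A. Garcia, H. Stichtenoth, A tower of Artin--Schreier extensions of
function fields attaining the Drinfeld--Vladut bound, \emph{Invent. Math.} 121
(1995), 211--222.

\bibitem{HS} L.~L. Hall-Seelig, New lower bounds for the Ihara function $A(q)$
for small primes, \emph{J. Number Theory} 133 (2013), 3319--3324.

\bibitem{Ihara} Y. Ihara, Some remarks on the number of rational points of
algebraic curves over finite fields, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA
Math.} 28 (1981), 721--724.

\bibitem{Ihara83} Y. Ihara, On unramified extensions of function fields over
finite fields, in \emph{Galois groups and their representations}, Adv. Stud.
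Pure Math. 2, 1983, 89--97.

\bibitem{JL} H. Jacquet, R.~P. Langlands, \emph{Automorphic forms on
$\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Katz} N.~M. Katz, \emph{Exponential sums and differential equations},
Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{Lafforgue} L. Lafforgue, Chtoucas de Drinfeld et correspondance de
Langlands, \emph{Invent. Math.} 147 (2002), 1--241.

\bibitem{Laumon} G. Laumon, Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} 65
(1987), 131--210.

\bibitem{LM} W.-C.~W. Li, H. Maharaj, Coverings of curves with asymptotically
many rational points, \emph{J. Number Theory} 96 (2002), 232--256.

\bibitem{NX} H. Niederreiter, C. Xing, \emph{Rational points on curves over
finite fields}, London Math. Soc. Lecture Note Ser. 285, 2001.

\bibitem{Serre} J.-P. Serre, Sur le nombre des points rationnels d'une courbe
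alg\'ebrique sur un corps fini, \emph{C. R. Acad. Sci. Paris} 296 (1983),
397--402.

\bibitem{Temkine} A. Temkine, Hilbert class field towers of function fields over
finite fields and lower bounds for $A(q)$, \emph{J. Number Theory} 87 (2001),
189--210.

\bibitem{TVZ} M.~A. Tsfasman, S.~G. Vl\u{a}du\c{t}, T. Zink, Modular curves,
Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound,
\emph{Math. Nachr.} 109 (1982), 21--28.

\end{thebibliography}

\end{document}
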